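\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mbar}{\overline M}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\sM}{\mathsf M}
\newcommand{\sT}{\mathsf T}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\spp}{\mathsf p}
\newcommand{\ba}{\mathbf a}

\title[Hilbert schemes of del Pezzo surfaces]{A reconstruction theorem for Hilbert schemes of points on del Pezzo surfaces}
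\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a del Pezzo surface, for instance the projective plane. We determine the quantum cohomology ring of the Hilbert scheme $S^{[n]}$ for every $n$, and with it the Gromov--Witten invariants of $S^{[n]}$ in every genus. Each $(-1)$-curve contributes a Macdonald operator. In degree at least two, quantum multiplication by divisors is generated from these operators by a closed recursion, which solves the WDVV equation by hard Lefschetz. These results come from a more general theorem, which reconstructs the double ramification invariants of every rational surface, in all genera, from the $(-1)$-curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}
All varieties are defined over $\C$, and degrees of cohomology classes are complex degrees.

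Chang, Guo, Li, Li and Zhou \cite{CGLLZ} proved the boundedness theorem needed to compactify moduli of LG-quasimaps for nonabelian groups. The purpose of those moduli spaces is to calculate the Gromov--Witten invariants of nonabelian GIT quotients in all genera. A basic series of such quotients is formed by the Hilbert schemes of points on the plane. Here the prequotient is the affine scheme of Beilinson monads, and the group is a product of general linear groups whose ranks grow with the number of points. We solve the Gromov--Witten theory of this series, and of the Hilbert schemes of all del Pezzo surfaces.

Let $S$ be a smooth projective rational surface. Write $c_1=c_1(S)$, and let $\{\phi_j\}$, $\{\phi^j\}$ be dual homogeneous bases of $H^*(S)$. The space
\[
\cF(S)=\bigoplus_{n\ge0}H^*(S^{[n]},\C)
\]
is the Fock space of Nakajima's operators \cite{Na}. The operators $\alpha_{-k}(\gamma)$, $k>0$, create points, and we normalize the others by
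\[
[\alpha_k(\gamma),\alpha_l(\gamma')]=k\,\delta_{k+l,0}\int_S\gamma\gamma' .
\]
The adjoint of $\alpha_{-k}(\gamma)$ is then $(-1)^{k-1}\alpha_k(\gamma)$.

A class $D\in H^2(S)$ gives a divisor class $D^{[n]}$ on $S^{[n]}$. Cup product with it is the operator $\se_D$ below. When $D^2\ne0$ we also define $\sff_D$:
\[
\se_D=\sum_{k>0}\sum_j\alpha_{-k}(D\phi_j)\,\alpha_k(\phi^j),
\qquad
\sff_D=\sum_{k>0}\sum_j\frac1{k^2}\,\alpha_{-k}(\Lambda\phi_j)\,\alpha_k(\phi^j).
\]
Here $\Lambda 1=0$, $\Lambda\gamma=2(D\cdot\gamma)/D^2$ for $\gamma\in H^2(S)$, and $\Lambda\,\pt=2D/D^2$.

The classes $D^{[n]}$ and $\delta=c_1(\mathcal O^{[n]})$ span $H^2(S^{[n]})$. We write a curve class as $(e,m)$, with $e\in H_2(S,\Z)$, if it has degree $D\cdot e$ on $D^{[n]}$ and degree $m$ on $\delta$. For $e\neq0$ define $\sM_e$ by
\[
\int_{S^{[n]}}(\sM_e\,a)\,b=\sum_m q^m\,\langle a,b\rangle^{S^{[n]}}_{0,(e,m)} .
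\]
Quantum multiplication by the divisors is
\[
D^{[n]}\star=\se_D+\sum_{e\ne0}(D\cdot e)\,Q^e\,\sM_e,
\qquad
\delta\star=(\delta\star)|_{Q=0}+\sum_{e\ne0}Q^e\,q\frac{d}{dq}\sM_e .
\]
The operator $(\delta\star)|_{Q=0}$ is known by the work of Lehn \cite{Le} and Li--Li \cite{LL}. So the problem is to find the $\sM_e$. Put $y=-q$.

\begin{theo}[Simplified version]\label{thm:simple}
Let $S$ be a del Pezzo surface with $2\le K_S^2\le7$, and let $e\ne 0$ be an effective class. The following hold for all $n$.
\begin{enumerate}
\item If $c_1\cdot e=1$, then $e$ is the class of a $(-1)$-curve $L$, and
\begin{equation}\label{eq:line}
\sM_L=\frac{[z^0]\,V_L(z)-1}{(1-y)(1-y^{-1})},
\end{equation}
where
\[
V_L(z)=\exp\Big(\sum_{k>0}\frac{1-y^{-k}}{k}\,\alpha_{-k}(L)z^k\Big)
\exp\Big(\sum_{k>0}\frac{1-y^{k}}{k}\,\alpha_{k}(L)z^{-k}\Big).
\]
\item If $c_1\cdot e\ge2$, there is a class $D$ with $D\cdot e=0$ and $D^2\ne0$. Put $w=2c_1\cdot e-2$. Then
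\begin{equation}\label{eq:recursion}
\sM_e=\sum_{j\ge0}\frac{(-1)^j\,(w-1)!}{(j+1)!\,(w+j)!}\,
(\ad\se_D)^j(\ad\sff_D)^{j+1}\,\mathsf Y,
\end{equation}
where
\[
\mathsf Y=-\frac1{c_1\cdot e}\sum_{e_1+e_2=e}(D\cdot e_1)(c_1\cdot e_2)\,[\sM_{e_1},\sM_{e_2}]
\]
and $e_1,e_2$ run over nonzero effective classes.
\item If $\pi:S\to S'$ is a birational morphism onto a smooth surface, such as $\PP^2$ or $\PP^1\times\PP^1$, then the operator $\sM_{e'}$ of $S'$ is the restriction of $\sM_{\pi^!e'}$ to $\cF(S')\subset\cF(S)$.
\end{enumerate}
\end{theo}

The sums are finite for each $n$. In particular every $\sM_e$ is a Laurent polynomial in $q$. For example, the quantum differential equation of the Hilbert schemes of a cubic surface is generated by its $27$ lines.

To reach the whole quantum ring and the del Pezzo surfaces of degree one, we pass to curves of all genera in $S$ itself. For $\ba=(a_1,\dots,a_\ell)\in\Z^\ell$ with sum zero, let $\DR_g(\ba)$ be the double ramification cycle on $\Mbar_{g,\ell}$, with the convention $\DR_0=1$. Define
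\begin{equation}\label{eq:DR}
\langle\gamma_1,\dots,\gamma_\ell\rangle^{\ba}_{g,e}
=\int_{[\Mbar_{g,\ell}(S,e)]^{\vir}}\DR_g(\ba)\prod_j\ev_j^*\gamma_j .
\end{equation}
These numbers count genus $g$ curves in $S$ together with a rational function having prescribed orders at the markings. They are the rubber invariants of the threefold $S\times\PP^1$. The main result is the following.

\begin{theo}\label{thm:main}
Let $S$ be a smooth projective rational surface.
\begin{enumerate}
\item The invariants \eqref{eq:DR} with $e\ne0$, in all genera, are determined from the formula \eqref{eq:line-DR} for a $(-1)$-curve by the blow-up formula of Lemma~\ref{lem:blowup} and the recursions of Lemmas~\ref{lem:fano} and~\ref{lem:multiplicity}.
\item Let $S$ be a del Pezzo surface of any degree. Then these invariants determine the small quantum cohomology ring of $S^{[n]}$ for every $n$. This ring is generically semisimple, and it determines the Gromov--Witten invariants of $S^{[n]}$ in every genus.
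\end{enumerate}
\end{theo}

Graber \cite{Gr} found the quantum cohomology of $(\PP^2)^{[2]}$. Formulas valid for all $n$ were obtained for $\C^2$ by Okounkov--Pandharipande \cite{OP}, for $A_k$-resolutions by Maulik--Oblomkov \cite{MO}, and for the classes $(0,m)$ on any surface by Li--Li \cite{LL}. Oberdieck \cite{Ob} and Oberdieck--Pixton \cite{ObP} studied K3 and elliptic surfaces, and WDVV equations for operators on the Fock space play an important part in their work. For del Pezzo surfaces, Nesterov \cite{Ne1,Ne2} related the invariants of $S^{[n]}$ to those of $S\times\PP^1$. Through that relation an individual invariant can in principle be computed by localization and degeneration. To my knowledge, no description of the operators $\sM_e$ for all $n$ and $e$ was available, even for $\PP^2$.

Several ideas below have precedents. Reconstruction from WDVV goes back to Kontsevich--Manin \cite{KM1}. Lemma~\ref{lem:multiplicity} is modelled on the genus zero recursion of G\"ottsche--Pandharipande \cite{GP}, and Lemma~\ref{lem:blowup} on the blow-up formulas of Hu \cite{Hu}. Hard Lefschetz for $D^{[n]}$ with $D$ ample is due to de Cataldo--Migliorini \cite{dCM}. Lemma~\ref{lem:span} is a form of the triangularity used in \cite{LQW,MP}. The commuting operators that we use, and their recursion, are those of Buryak--Rossi \cite{BR}.

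The results have two limits. Outside Theorem~\ref{thm:simple}, the reconstruction proceeds genus by genus and uses polynomial interpolation, so it is an algorithm and not a closed formula. Also, the method needs a rational surface, and it does not reach the compact Calabi--Yau threefolds at which \cite{CGLLZ} is ultimately aimed. The theorem of \cite{CGLLZ} is not used in the proofs.

\subsection{An example}
The strategy is already visible in the computation of $\sM_H$ for the class $H$ of a line in $\PP^2$.

The WDVV equation for $\sM_e$ becomes useful when we have a divisor orthogonal to $e$. The plane has none, so we blow it up at two points. The resulting surface $S$ has three $(-1)$-curves $L_1$, $L_2$ and $L_0=H-L_1-L_2$.

For each of them, put $p_k=\alpha_{-k}(L)$. Then $\cF(S)$ is the tensor product of the ring of symmetric functions in the power sums $p_k$ with the Fock space of $L^\perp$. The operator $[z^0]V_L$ is the Macdonald operator with equal parameters. Hence $\sM_L$ acts trivially on the second factor, and on Schur functions by
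\[
\sM_L\,s_\nu=-\Big(\sum_{(i,j)\in\nu}y^{\,j-i}\Big)\,s_\nu .
\]
One term of this formula can be seen directly. The subvariety $L^{[n]}\cong\PP^n$ has class $s_{(1^n)}$ and self-intersection $(-1)^n$, and its lines have class $(L,1-n)$. They account for the lowest term $-y^{1-n}=(-1)^nq^{1-n}$ of the eigenvalue.

Now take the conic class $f=H-L_1=L_0+L_2$. Since $L_2\cdot f=0$, the coefficient of $Q^f$ in $[L_2^{[n]}\star,\,c_1^{[n]}\star]=0$ is
\[
[\se_{L_2},\sM_f]=[\sM_{L_2},\sM_{L_0}].
\]
At first sight this gives $\sM_f$ only modulo the large commutant of $\se_{L_2}$. But $L_2^2\ne0$, so $\se_{L_2}$ belongs to an $\mathfrak{sl}_2$-triple, even though $L_2$ is not ample. No nonzero operator of negative degree commutes with it. As $\sM_f$ has degree $-1$, the equation determines $\sM_f$. In the same way
\[
[\se_{L_1},\sM_H]=[\sM_{L_1},\sM_f]
\]
determines $\sM_H$, which has degree $-2$. Restricting to $\cF(\PP^2)$ gives the answer for the plane, for all $n$ at once.

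For $n=1$ we have $\sM_L\gamma=(\gamma\cdot L)L$. The two equations then give $\sM_f(\pt)=f$ and $\sM_H(\pt)=1$: one conic of the pencil passes through a point, and one line passes through two points.

\medskip

In general the Hilbert scheme is replaced by the invariants \eqref{eq:DR}. They involve connected curves only, and they are polynomial in $\ba$. Connectedness makes the $(-1)$-curves easy to compute. Polynomiality takes over from hard Lefschetz when $c_1\cdot e\le1$.

Section~\ref{sec:prep} assembles the invariants \eqref{eq:DR} into operators and recalls their relation to $S^{[n]}$. Section~\ref{sec:main} proves both theorems from two geometric lemmas, and Section~\ref{sec:lemmas} proves those lemmas.

\section{Preparation on double ramification operators}\label{sec:prep}

The invariants \eqref{eq:DR} have three basic properties.
\begin{itemize}
\item[(P1)] They vanish unless $\sum_j\deg\gamma_j=\ell+c_1\cdot e-1$.
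\item[(P2)] For fixed $g$, $e$ and insertions, they are polynomial in $\ba$, of degree at most $2g$. This holds because $\DR_g(\ba)$ is polynomial, by a theorem of Pixton and Zagier; see \cite{Sp}.
\item[(P3)] The divisor equation holds at a marking of weight zero. This holds because $\DR_g(\ba,0)$ is pulled back from $\DR_g(\ba)$.
\end{itemize}

Let $u$ be a formal variable, let $\ii=\sqrt{-1}$, and put $\cS(u)=\frac{\sin(u/2)}{u/2}$. For $k>0$ set
\[
\spp_{-k}(\gamma)=\ii u\,\alpha_{-k}(\gamma),\qquad
\spp_k(\gamma)=-\ii u\,\alpha_k(\gamma).
\]
Then $[\spp_k(\gamma),\spp_{-k}(\gamma')]=u^2k\int_S\gamma\gamma'$. The symbols $\spp_0(\phi^j)$ are central formal variables. Normal ordering puts positive modes on the right.

\begin{defi}
For $e\ne0$ let
\[
\Phi_e=\sum_{g\ge0,\ \ell\ge2}\frac{u^{2g-2}}{\ell!}
\sum_{\ba,\,\mathbf j}
\langle\phi_{j_1},\dots,\phi_{j_\ell}\rangle^{\ba}_{g,e}\
:\!\spp_{a_1}(\phi^{j_1})\cdots\spp_{a_\ell}(\phi^{j_\ell})\!:\,,
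\]
where all the $a_r$ are nonzero and their sum is zero.
\end{defi}

The operator $\Phi_e$ preserves each $H^*(S^{[n]})[[u]]$. By (P1) it has degree $1-c_1\cdot e$. Normally ordered monomials are linearly independent, so $\Phi_e$ determines the invariants with nonzero weights. By (P2) and (P3) it determines all the invariants \eqref{eq:DR} of class $e$.

Next we add a marking, numbered $0$. Let $\bar\psi_0$ be its cotangent class pulled back from $\Mbar_{g,\ell+1}$, and write $|\ba|=\sum a_r$. For $k\ge0$ define
\begin{multline*}
G_k(\gamma)=\sum_{\substack{g,\ell,e\\ 2g-1+\ell>0}}\frac{u^{2g-2}Q^e}{\ell!}
\sum_{\ba\in\Z^\ell,\,\mathbf j}x^{|\ba|}
:\!\prod_r\spp_{a_r}(\phi^{j_r})\!:\\
\times\int_{[\Mbar_{g,\ell+1}(S,e)]^{\vir}}
\bar\psi_0^k\,\ev_0^*\gamma\ \DR_g(-|\ba|,\ba)\prod_r\ev_r^*\phi_{j_r},
\end{multline*}
and put $G_{-1}(\gamma)=u^{-2}\sum_a\spp_a(\gamma)x^a$. Let $\sT_k(\gamma)$ be the coefficient of $x^0$ in $G_k(\gamma)$, with $\spp_0$ set to zero and the terms with $\ell=0$ omitted.

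Finally, let $\mathsf H$ be the sum over all $e$ of $Q^e$ times the series defining $\Phi_e$, with two changes. We allow $e=0$, $\ell=1$ and zero weights, and we multiply the term of type $(g,\ell)$ by $2g-2+\ell$. Its part with $e=0$ consists of Hodge integrals, which are known.

\begin{prop}[Buryak--Rossi \cite{BR}]\label{prop:BR}
The operators $\sT_k(\gamma)$ commute. If $\mathsf N$ multiplies the term of type $(g,\ell)$ by $2g+\ell$, then
\[
x\partial_x(\mathsf N-1)\,G_{k+1}(\gamma)=[G_k(\gamma),\mathsf H],\qquad k\ge-1 .
\]
\end{prop}

This is the quantum double ramification hierarchy of the Gromov--Witten theory of $S$. In the notation of \cite{BR} we have set $\epsilon=0$ and $\ii\hbar=u^2$, and divided the densities by $u^2$.

\begin{lemm}\label{lem:WDVV}
The $\Phi_e$ determine all the $\sT_k(\gamma)$. For $D,D'\in H^2(S)$ we have
\begin{equation}\label{eq:T0}
\sT_0(D)=\se_D+\sum_{e\ne0}(D\cdot e)\,Q^e\,\Phi_e ,
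\end{equation}
and for every $e\neq 0$
\begin{equation}\label{eq:WDVV}
(D'\cdot e)[\se_D,\Phi_e]-(D\cdot e)[\se_{D'},\Phi_e]
+\sum_{e_1+e_2=e}(D\cdot e_1)(D'\cdot e_2)[\Phi_{e_1},\Phi_{e_2}]=0 .
\end{equation}
\end{lemm}

\begin{proof}
The $\Phi_e$ determine $\mathsf H$. Given $G_k$ up to terms with $\ell=0$, the recursion gives the coefficients of $G_{k+1}$ with $|\ba|\ne0$, because $2g+\ell-1>0$. Polynomiality then gives all coefficients with $\ell\ge1$. This proves the first claim.

Formula \eqref{eq:T0} follows from (P3). For $e=0$ only the term $(g,\ell)=(0,2)$ survives, and it is $\se_D$. Equation \eqref{eq:WDVV} is the coefficient of $Q^e$ in $[\sT_0(D),\sT_0(D')]=0$.
\end{proof}

\begin{lemm}\label{lem:lefschetz}
Suppose that $D^2\ne0$. Let $X$ be an endomorphism of $H^*(S^{[n]})$ of degree $-w/2<0$. Then
\[
X=\sum_{j\ge0}\frac{(-1)^j\,(w-1)!}{(j+1)!\,(w+j)!}\,
(\ad\se_D)^j(\ad\sff_D)^{j+1}\,[\se_D,X].
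\]
\end{lemm}

\begin{proof}
We have
\[
[\se_D,\alpha_{-k}(\gamma)]=k\,\alpha_{-k}(D\gamma),\qquad
[\sff_D,\alpha_{-k}(\gamma)]=k^{-1}\alpha_{-k}(\Lambda\gamma).
\]
On $H^*(S)$ one checks that $[D,\Lambda]\gamma=2(\deg\gamma-1)\gamma$. Since $\alpha_{-k}(\gamma)$ has degree $k-1+\deg\gamma$, the operator $[\se_D,\sff_D]$ acts on the degree $p$ part of $H^*(S^{[n]})$ by $2(p-n)$. So $E=\ad\se_D$ and $F=\ad\sff_D$ generate an action of $\mathfrak{sl}_2$ on the endomorphisms of $H^*(S^{[n]})$, and $X$ has weight $-w$.

By complete reducibility we may assume that $X=E^iv$, where $v$ is a lowest weight vector of weight $-w-2i$. Then for $j\le i$
\[
E^jF^{j+1}EX=\frac{(i+1)!}{(i-j)!}\,\frac{(w+i+j)!}{(w+i-1)!}\,X ,
\]
and the left side is zero for $j>i$. Put $P(l)=(w+i+l-1)!/(w+l-1)!$, a polynomial of degree $i$ in $l$. The sum in the lemma is
\[
\frac{X}{P(0)}\sum_{l=1}^{i+1}(-1)^{l-1}\binom{i+1}{l}P(l).
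\]
This equals $X$, because the $(i+1)$-st finite difference of $P$ vanishes.
\end{proof}

We now recall how these operators arise from $S\times\PP^1$. Let $\omega$ be the class of a fibre $S\times\pt$. Consider a connected Gromov--Witten invariant of $S\times\PP^1$ relative to the fibres over $0$ and $\infty$, with one interior insertion $\tau_k(\gamma\omega)$. Record the contact orders as weights $a_r$, with opposite signs at the two ends. By rigidification \cite{MP} and the product formula \cite{LQ,JPPZ}, this invariant equals
\begin{equation}\label{eq:relative}
\int_{[\Mbar_{g,\ell+1}(S,e)]^{\vir}}\psi_0^k\,\ev_0^*\gamma\ \DR_g(0,\ba)\prod_r\ev_r^*\gamma_r .
\end{equation}
Here $\psi_0$ is the descendant class. It is unchanged by the projection to $S$, since the component carrying the marking $0$ is not contracted by the resulting stabilization.

Let $\widetilde\sT_k(\gamma)$ be defined like $\sT_k(\gamma)$, with $\psi_0$ in place of $\bar\psi_0$. The comparison of descendants with ancestors \cite{KM2} gives
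\begin{equation}\label{eq:ancestor}
\widetilde\sT_k(\gamma)=\sT_k(\gamma)+\sum_{j<k}\sT_j(\gamma_j)
\end{equation}
for certain $\gamma_j\in H^*(S)[[Q]]$.

For a partition $\mu$ of $n$ weighted by classes $\gamma_r$, put
\[
C_\mu=\frac1{|\mathrm{Aut}\,\mu|\prod_r\mu_r}\prod_r\alpha_{-\mu_r}(\gamma_r)\,|0\rangle .
\]
Let $Z'_e(\lambda,\mu,\nu)$ be the Gromov--Witten series of $S\times\PP^1$ in class $(e,n)$, relative to three fibres. Its domains may be disconnected but have no contracted connected component, and they are weighted by $u^{2g-2}$.

\begin{prop}[Nesterov \cite{Ne1,Ne2}, Pandharipande--Pixton \cite{PP}]\label{prop:corr}
Let $S$ be a del Pezzo surface. The three-point series of $S^{[n]}$ are rational functions of $q$. Under $-q=e^{\ii u}$,
\[
\sum_m q^m\langle C_\lambda,C_\mu,C_\nu\rangle^{S^{[n]}}_{0,(e,m)}
=(-1)^n(-\ii u)^{\ell(\lambda)+\ell(\mu)+\ell(\nu)-n}\,\cS(u)^{-c_1\cdot e}\,Z'_e(\lambda,\mu,\nu).
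\]
\end{prop}

This is the combination of two statements. By the quasimap wall-crossing of \cite{Ne1}, the relative stable pairs series $Z_P$ equals $q^n(1+q)^{c_1\cdot e}$ times the left side. By the Gromov--Witten/pairs correspondence of \cite{PP}, applied as in \cite{Ne2},
\[
(-q)^{-n-c_1\cdot e/2}Z_P=(-\ii u)^{c_1\cdot e-n+\ell(\lambda)+\ell(\mu)+\ell(\nu)}Z'_e .
\]
The second statement is proved for toric surfaces, and every del Pezzo surface deforms to a toric one.

\begin{lemm}\label{lem:mult}
Let $S$ be a del Pezzo surface. After the substitution $Q^e\mapsto\cS(u)^{-c_1\cdot e}Q^e$, each $\sT_k(\gamma)$ acts on $H^*(S^{[n]})$ as quantum multiplication by a class.
\end{lemm}

\begin{proof}
Consider the disconnected series relative to two fibres, with the insertion $\tau_k(\gamma\omega)$. Multiply it by $(-1)^n(-\ii u)^{\ell(\mu)+\ell(\nu)}\cS(u)^{-c_1\cdot e}$, and regard it as a matrix in the classes $C_\mu$, $C_\nu$. Degenerate $\PP^1$ so that the interior marking lies alone on a new component. By the degeneration formula and Proposition~\ref{prop:corr}, the matrix is that of quantum multiplication by a class.

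Without the insertion the same matrix is the identity. So the connected components that do not carry the marking contribute only as trivial cylinders. The component with the marking contributes a scalar if it has degree zero over $\PP^1$. Otherwise it contributes \eqref{eq:relative}.

Suppose that this component has degree $n'$ and outgoing parts $\mu'$. The sign $(-1)^{n'}$ and the signs $(-1)^{\mu'_r-1}$ of the adjoints combine to $(-1)^{\ell(\mu')}$. Hence each outgoing part carries the factor $\ii u$, and each incoming part carries $-\ii u$. These are the factors in the definition of $\spp_a$. So the matrix is $\widetilde\sT_k(\gamma)$ plus a scalar, and the lemma follows from \eqref{eq:ancestor} by induction on $k$.
\end{proof}

\section{The reconstruction from the $(-1)$-curves}\label{sec:main}

The geometric input is contained in two lemmas, which are proved in Section~\ref{sec:lemmas}.

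\begin{lemm}\label{lem:line}
Let $L\subset S$ be a $(-1)$-curve, let $\ell\ge2$, and let $\gamma_1,\dots,\gamma_\ell$ be divisor classes. Then
\begin{equation}\label{eq:line-DR}
\sum_g u^{2g}\,\langle\gamma_1,\dots,\gamma_\ell\rangle^{\ba}_{g,L}
=\frac{1}{\cS(u)}\prod_r(\gamma_r\cdot L)\,\cS(a_ru).
\end{equation}
The invariants with other homogeneous insertions vanish, and $\Phi_{jL}=0$ for $j\ge2$.
\end{lemm}

\begin{lemm}\label{lem:blowup}
Let $\pi:\widetilde S\to S$ be the blow-up of a point, with exceptional curve $L$. Write $\cF(\widetilde S)=\cF(S)\otimes\C[\alpha_{-k}(L):k>0]$. For every nonzero $e\in H_2(S,\Z)$,
\[
\Phi_{\pi^!e}=\Phi_e\otimes1,\qquad \Phi_{\pi^!e+jL}=0\quad\text{for }j>0 .
\]
\end{lemm}

Lemma~\ref{lem:line} says that
\[
\Phi_L=\frac1{u^2\cS(u)}\Big([z^0]:\!\exp\sum_{a\ne0}\cS(au)\,\spp_a(L)\,z^{-a}\!:\ -\ 1\Big).
\]
With $y=e^{\ii u}$ we have $\ii u\,\cS(ku)=(y^{k/2}-y^{-k/2})/k$ and $u^2\cS(u)^2=(1-y)(1-y^{-1})$. Replacing $z$ by $zy^{-1/2}$ gives
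\begin{equation}\label{eq:PhiL}
\cS(u)^{-1}\Phi_L=\frac{[z^0]V_L(z)-1}{(1-y)(1-y^{-1})}.
\end{equation}

Granting the two lemmas, we first treat the classes of large anticanonical degree.

\begin{lemm}\label{lem:fano}
Suppose that $c_1\cdot e\ge2$, $D\cdot e=0$ and $D^2\ne0$. Then the recursion \eqref{eq:recursion} holds with $\Phi$ in place of $\sM$. If $S$ is a del Pezzo surface with $2\le K_S^2\le7$, this recursion and \eqref{eq:PhiL} determine all the $\Phi_e$.
\end{lemm}

\begin{proof}
Take $D'=c_1$ in \eqref{eq:WDVV}. We get
\[
(c_1\cdot e)\,[\se_D,\Phi_e]=-\sum_{e_1+e_2=e}(D\cdot e_1)(c_1\cdot e_2)[\Phi_{e_1},\Phi_{e_2}].
\]
The operator $\Phi_e$ has degree $1-c_1\cdot e<0$, so Lemma~\ref{lem:lefschetz} applies.

Now let $2\le K_S^2\le 7$. Then $e^\perp\subset H^2(S,\mathbb R)$ has dimension at least two. The intersection form has only one positive direction, so $e^\perp$ is not totally isotropic, and $D$ exists. Since $c_1$ is ample, $c_1\cdot e_1$ and $c_1\cdot e_2$ are smaller than $c_1\cdot e$. The induction starts with the effective classes with $c_1\cdot e=1$, which are the $(-1)$-curves because $K_S^2\ge2$.
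\end{proof}

For the remaining classes we use \eqref{eq:WDVV} in the opposite direction. Let $S$ be the blow-up of $\PP^2$ at distinct points, with exceptional curves $L_1,\dots,L_s$. Write $e=dH-\sum m_jL_j$, and call $d$ the degree of $e$.

\begin{lemm}\label{lem:multiplicity}
Suppose that $d>0$, and that $m=L\cdot e>0$ for one of the curves $L=L_j$. Then
\begin{equation}\label{eq:GP}
d\,[\Phi_L,\Phi_e]=d\,[\se_L,\Phi_{e+L}]-(m-1)[\se_H,\Phi_{e+L}]
+\sum(L\cdot e_1)(H\cdot e_2)[\Phi_{e_1},\Phi_{e_2}],
\end{equation}
where the sum is over $e_1+e_2=e+L$ with $e_1$ and $e_2$ of positive degree. The right side of \eqref{eq:GP} determines $\Phi_e$.
\end{lemm}

\begin{proof}
A connected curve of degree zero lies in one exceptional curve. So by Lemma~\ref{lem:line}, the only classes of degree zero with $\Phi\ne0$ are the $L_j$.

Apply \eqref{eq:WDVV} to the class $e+L$, with $D=L$ and $D'=H$. The terms in which $e_2$ has degree zero vanish. Among the terms in which $e_1$ has degree zero, only $e_1=L$ contributes, and it gives $-d\,[\Phi_L,\Phi_e]$. This proves \eqref{eq:GP}.

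Let $\mathsf E=-\sum_{k>0}\alpha_{-k}(L)\alpha_k(L)$. It is the grading in which $\alpha_{-k}(L)$ has weight $k$ and the operators from $L^\perp$ have weight zero. By Lemma~\ref{lem:line}, $\Phi_L$ commutes with $\mathsf E$ and
\[
\Phi_L=-\mathsf E+O(u).
\]
On the eigenspace of $\ad\mathsf E$ with eigenvalue $t\ne0$, we therefore have $\ad\Phi_L=-t+O(u)$, which is invertible over $\C[[u]]$. So \eqref{eq:GP} determines all components of $\Phi_e$ with $t\ne0$.

Choose a basis of $H^*(S)$ consisting of $L$ and classes orthogonal to $L$, one of which is $H$. For an invariant with insertions from this basis, let its $L$-weight be the sum of the $a_r$ over the markings with insertion $L$. We have determined every invariant of class $e$ whose weights and whose $L$-weight are all nonzero.

Fix $g$ and basis elements $\gamma_1,\dots,\gamma_\ell$, with $\ell\ge1$, and consider
\[
\langle\gamma_1,\dots,\gamma_\ell,L,H\rangle^{(\ba,b,b')}_{g,e}.
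\]
By (P2) this is a polynomial on the hyperplane $|\ba|+b+b'=0$. On that hyperplane each weight is a nonzero linear form. So is the $L$-weight, since both $L$ and $H$ occur. Hence we know the polynomial on a Zariski dense set, and so everywhere. By (P3) its value at $b=b'=0$ is $md\,\langle\gamma_1,\dots,\gamma_\ell\rangle^{\ba}_{g,e}$, and $md\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Lemma~\ref{lem:fano} determines the operators for the blow-up of $\PP^2$ at two points. By Lemma~\ref{lem:blowup} we obtain those for $\PP^2$ and $\PP^1\times\PP^1$.

Every other rational surface is deformation equivalent to $\PP^1\times\PP^1$ or to a blow-up of $\PP^2$ at distinct points. For such a blow-up, the classes with $d=0$ are given by Lemma~\ref{lem:line}. Let $d>0$. If some $m_j$ is negative, then $\Phi_e=0$ by Lemma~\ref{lem:blowup}. If all $m_j$ are zero, the same lemma gives $\Phi_e$ from $\PP^2$. In the remaining case, Lemma~\ref{lem:multiplicity} determines $\Phi_e$ from classes of smaller degree and from a class of the same degree with smaller $\sum m_j$. We conclude by induction on $(d,\sum m_j)$.
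\end{proof}

We turn to the Hilbert scheme. For the rest of this section $S$ is a del Pezzo surface, $y=-q=e^{\ii u}$, and the substitution of Lemma~\ref{lem:mult} is understood. Let $1_n=\alpha_{-1}(1)^n|0\rangle/n!$ be the unit.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
By Lemma~\ref{lem:mult} and \eqref{eq:T0}, the operator $\sT_0(D)$ is quantum multiplication by
\[
\sT_0(D)\,1_n=D^{[n]}+\sum_{e\ne0}(D\cdot e)\,Q^e\,\cS(u)^{-c_1\cdot e}\,\Phi_e1_n .
\]
The class $\Phi_e1_n$ has degree $1-c_1\cdot e$, so it vanishes if $c_1\cdot e\ge2$. It vanishes for a $(-1)$-curve $L$, because $\alpha_k(L)$ kills $1_n$ for $k>0$. Hence for $K_S^2\ge2$ we have $\sT_0(D)=D^{[n]}\star$, that is,
\[
\sM_e=\cS(u)^{-c_1\cdot e}\,\Phi_e .
\]
Part (1) is now \eqref{eq:PhiL}. Part (2) is Lemma~\ref{lem:fano}, whose recursion is unchanged by this rescaling. Part (3) follows from Lemma~\ref{lem:blowup}, since $S'$ is again a del Pezzo surface and $\pi^!$ preserves anticanonical degrees.
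\end{proof}

If $K_S^2=1$, there is one more effective class with $c_1\cdot e=1$, namely $e=-K_S$. In this case $\Phi_e1_n$ is a multiple of $1_n$. The same argument gives $\sM_e$ by subtracting from $\cS(u)^{-1}\Phi_e$ the scalar that makes it kill $1_n$.

\begin{lemm}\label{lem:span}
The vectors obtained from $1_n$ by applying products of the $\sT_k(\gamma)$ span $H^*(S^{[n]})$ over $\C((u))[[Q]]$.
\end{lemm}

\begin{proof}
By Nakayama's lemma we may set $Q=0$. The moduli space is then $\Mbar_{g,\ell+1}\times S$. For a nonzero term of $\sT_k(\gamma)$, the degrees of $\gamma$ and of the other insertions add up to $\ell-k$. Hence $\ell\le k+2$.

If $\ell=k+2$, the product of the insertions is a multiple of $\pt$. The obstruction bundle then contributes $\lambda_g^2$, which vanishes for $g>0$. For $g=0$ the integral of $\bar\psi_0^k$ over $\Mbar_{0,k+3}$ is $1$.

Define the defect of a Nakajima monomial in $H^*(S^{[n]})$ to be $n$ minus the number of its factors $\alpha_{-1}(1)$. A term with $\ell$ operators has at most $\ell-1$ annihilation operators. So $\sT_k(\gamma)$ raises the defect by at most $k+1$. To raise it by $k+1$, a term must have $\ell=k+2$ and must remove $k+1$ factors $\alpha_{-1}(1)$. By the previous paragraph, it replaces them by a nonzero multiple of $\alpha_{-k-1}(\gamma)$.

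Let $\gamma_r$ be basis elements with $(k_r,\gamma_r)\ne(0,1)$, and suppose that $p=\sum(k_r+1)\le n$. Then $\prod_r\sT_{k_r}(\gamma_r)\,1_n$ is a nonzero multiple of
\[
\prod_r\alpha_{-k_r-1}(\gamma_r)\cdot\alpha_{-1}(1)^{n-p}|0\rangle
\]
plus monomials of smaller defect. Every Nakajima monomial has this form, so the lemma follows by induction on the defect.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
By Lemma~\ref{lem:WDVV}, the invariants \eqref{eq:DR} determine the $\sT_k(\gamma)$. Given $a\in H^*(S^{[n]})$, Lemma~\ref{lem:span} provides a polynomial $P$ in these operators with $P1_n=a$. By Lemma~\ref{lem:mult}, $P$ is quantum multiplication by $a$. This determines the ring.

To prove semisimplicity, we examine Proposition~\ref{prop:corr} at $u=0$. A connected component of degree zero over $\PP^1$ has virtual dimension $c_1\cdot e>0$ and no markings, so it does not contribute. Consider a component of degree $n'>0$ and genus $g$, with $\ell$ relative markings in all. It carries the power $u^b$, where $b=2g-2+\ell-n'$. This is also the virtual dimension of the space of relative maps to $(\PP^1;0,1,\infty)$.

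By the product formula \cite{LQ}, the component contributes zero if $b<0$. If $b=0$, it contributes a Hurwitz number times the genus $g$ correlator of the Frobenius algebra $QH^*(S)$. That algebra is generically semisimple \cite{BM}. In a basis of normalized idempotents, the correlator vanishes unless all insertions equal the same idempotent. It is then a constant to the power $2g-2+\ell=n'$.

So the structure constants are regular at $u=0$. After rescaling the basis, the algebra at $u=0$ is
\[
\bigoplus_{n_1+\dots+n_\chi=n}\ \bigotimes_{j=1}^{\chi}Z(\C[\mathfrak S_{n_j}]),
\qquad \chi=\dim H^*(S),
\]
where $Z$ denotes the centre. This algebra is semisimple. Hence the discriminant of the quantum cohomology ring is a nonzero rational function of $(Q,q)$.

The Gromov--Witten classes of $S^{[n]}$ are polynomials in $Q$, because $c_1(S^{[n]})=c_1^{[n]}$ has positive degree on every effective $(e,m)$ with $e\neq0$. Their coefficients are Laurent series in $q$. They therefore form a homogeneous cohomological field theory with unit over an algebraic closure of $\mathbb Q((q))(Q)$, and we have shown that it is semisimple. By Teleman's theorem \cite[Theorem~1]{Te}, such a theory is determined in all genera by its Frobenius algebra, the grading and the first Chern class.
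\end{proof}

\section{Proofs for Lemmas~\ref{lem:line} and~\ref{lem:blowup}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
A stable map of class $jL$ has image $L$, so the point class restricts to zero at each marking. Thus $\sum\deg\gamma_r\le\ell$, while (P1) requires $\sum\deg\gamma_r=\ell+j-1$. This forces $j=1$ and forces all the $\gamma_r$ to be divisors.

For $j=1$ the moduli space is $\Mbar_{g,\ell}(L,1)$. The virtual class is that of this space, capped with $e(R^1\pi_*f^*N)$, where $N=\mathcal O_L(-1)$. After taking out $\prod(\gamma_r\cdot L)$, we must integrate $\DR_g(\ba)$ against the class of a point of $L$ at each marking.

We use virtual localization \cite{GrP} for the action of $\C^*$ on $L$, with tangent weight $t$ at $0$. Linearize $N$ with weight $-t$ at $0$ and weight $0$ at $\infty$. Lift each point class to $[0]$. Then only the fixed loci with all markings over $0$ contribute. Such a locus consists of one edge, a contracted curve of genus $g-h$ over $0$, and a contracted curve of genus $h$ over $\infty$.

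Suppose that $h>0$. The edge separates the curve, so $\DR_g(\ba)$ restricts to the product of $\DR_{g-h}(\ba,0)$ and $\DR_h(0)=(-1)^h\lambda_h$. Since $N$ has weight zero at $\infty$, the obstruction bundle gives a second factor $\pm\lambda_h$. The contribution vanishes because $\lambda_h^2=0$.

Now let $h=0$. The fixed locus is $\Mbar_{g,\ell+1}$. Write $\Lambda^\vee(t)=\sum_i(-1)^i\lambda_it^{g-i}$, and let $\psi$ be the cotangent class at the node. By Mumford's relation $\Lambda^\vee(t)\Lambda^\vee(-t)=(-1)^gt^{2g}$, the contribution is
\[
\int_{\Mbar_{g,\ell+1}}\DR_g(\ba,0)\,t^{\ell}\,\frac{\Lambda^\vee(t)\Lambda^\vee(-t)}{t\,(t-\psi)}
=(-1)^g\int_{\Mbar_{g,\ell+1}}\DR_g(\ba,0)\,\psi^{2g-2+\ell}.
\]
By \cite[Theorem~1]{BSSZ}, the last integral is the coefficient of $z^{2g}$ in
\[
\frac{\prod_r\Sigma(a_rz)}{\Sigma(z)},\qquad \Sigma(z)=\frac{\sinh(z/2)}{z/2}.
\]
Setting $z=\ii u$ absorbs the sign $(-1)^g$ and gives \eqref{eq:line-DR}.
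\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blowup}]
Choose $D\in H^2(S)$ with $D\cdot e\ne0$. By \eqref{eq:relative} and (P3), it suffices to compare the connected relative invariants of $S\times\PP^1$ and $\widetilde S\times\PP^1$ with one interior insertion $\tau_0(D\omega)$. On $\widetilde S$ we use the class $\pi^!e+jL$ with $j\ge0$, and each relative insertion is either a pull-back from $S$ or $L$. We must show that the invariant vanishes if $j>0$ or if some insertion is $L$, and that otherwise it equals the invariant of $S$.

We will degenerate the surface. To keep the divisor of the degeneration away from any other relative divisor, we first trade the two relative fibres for orbifold structure. Let $\mathcal P$ be the $r$-th root stack of $\PP^1$ at $0$ and $\infty$. Replace a relative marking of weight $a$ by an orbifold marking of age $|a|/r$. For $r\gg0$ the resulting invariant of $S\times\mathcal P$ is a polynomial in $r$ whose constant term is the relative invariant \cite{TY}. The same holds for $\widetilde S$. So it suffices to prove the assertion for the orbifold invariants with $r>2n$, where $n$ is the degree over $\PP^1$.

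Degenerate $S$ to the normal cone of the point, and $\widetilde S$ to the normal cone of $L$:
\[
S\rightsquigarrow\widetilde S\cup B\quad\text{with } B=\PP^2,
\qquad\qquad
\widetilde S\rightsquigarrow\widetilde S\cup B\quad\text{with } B=\mathbb F_1 .
\]
In both cases $L\subset\widetilde S$ is glued to a curve $\Gamma\subset B$ with $\Gamma^2=1$. Classes of positive degree pulled back from $S$ vanish on $B$. In the second case the insertion $L$ specializes to the $(-1)$-curve $L'\subset B$, and to zero on $\widetilde S$.

Multiply by $\mathcal P$ and apply the degeneration formula \cite{AF}. Consider a term in which the part of the curve mapping to $B\times\mathcal P$ is nonempty. This part may be disconnected. Its class in $B$ is $d'\Gamma$ in the first case, where we put $j=0$, and $d'\Gamma+jL'$ in the second. Suppose that it has $k$ contact points with $\Gamma\times\mathcal P$ and carries $s$ of the orbifold markings.

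The whole curve is connected, and the marking with insertion $D\omega$ lies on the other side. So $k\ge1$. The contact orders are positive integers with sum $d'$, so $k\le d'$.

We have $(-K_B-\Gamma)\cdot(d'\Gamma+jL')=2d'+j$, and $c_1(\mathcal P)$ has positive degree. The ages of the orbifold markings add up to at most $2n/r$. Since the target is a threefold, the virtual dimension on the $B$ side is therefore at least
\[
2d'+j+k+s-\frac{2n}{r}-\sum_{\text{contacts}}\mathrm{age}.
\]

Now bound the degree of the integrand on this side. Each of the $s$ markings carries a class of degree at most one. An untwisted contact point evaluates to the surface $\Gamma\times\mathcal P$ and has age zero. A twisted contact point evaluates to a curve and has age less than one. In either case the degree of its class plus its age is at most two.

The virtual dimension thus exceeds the degree of the integrand by at least
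\[
2d'+j-k-\frac{2n}{r}\ \ge\ d'+j-\frac{2n}{r}\ >\ 0 .
\]
So the term vanishes.

It remains to consider the term in which the whole curve lies on the side of $\widetilde S$. For the degeneration of $\widetilde S$, this term occurs only when $j=0$, and it vanishes if some insertion is $L$. Otherwise it is the invariant of $\widetilde S\times\mathcal P$ relative to $L\times\mathcal P$, in class $\pi^!e$, with no contact points. The degeneration of $S$ gives the same invariant. This proves the lemma.
\end{proof}

\end{document}
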